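\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPbar}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Jcal}{\mathcal{J}}

\title{Exotic diffeomorphisms of infinite order on $\#^2(S^2\times S^2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Exotic diffeomorphisms of infinite order on closed simply connected 4-manifolds are usually obtained by stabilising an exotic smooth structure. We obtain them instead by surgery on a homotopically essential loop in a symplectic homology $S^2\times S^2$. We prove that the smooth Torelli group of the standard $\#^2(S^2\times S^2)$ surjects onto a free abelian group of infinite rank. It follows that the space of positive scalar curvature metrics on this manifold has infinitely many components.
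\end{abstract}

\maketitle

\section{Introduction}

In 1998, Ruberman used parametrised gauge theory to find diffeomorphisms of 4-manifolds which are isotopic to the identity continuously but not smoothly \cite{Rub98}. Such diffeomorphisms are called exotic, and a basic problem is to decide which of the standard small 4-manifolds have them. For spin manifolds, Baraglia-Konno gave examples on $\#^n(S^2\times S^2)\,\#\, nK3$ with $n\geq 2$ \cite{BK}. The case $b^+=2$ was taken up by Qiu \cite{Qiu1} and by Baraglia-Tomlin \cite{BT}, who showed that the exotic diffeomorphisms of $2\CP\# n\CPbar$ form a group of infinite rank when $n\geq 10$. In this paper we treat the manifold
\[
W=(S^2\times S^2)\,\#\,(S^2\times S^2).
\]
The integer-valued Seiberg-Witten invariants of a diffeomorphism require $b^+$ to be even and positive, so no closed simply connected spin manifold with smaller second Betti number carries them.

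Let $X$ be a closed, oriented, simply connected smooth 4-manifold. The Torelli group $\Tcal(X)$ consists of the smooth isotopy classes of diffeomorphisms which act trivially on homology. By Quinn's theorem \cite{Quinn,GGHKP}, its non-trivial elements are exactly the classes of exotic diffeomorphisms. Below is our main result.

\begin{theorem}\label{Tintro:Main}
The group $\Tcal(W)$ surjects onto $\Z^\infty=\bigoplus_{i=1}^\infty\Z$.
\end{theorem}

The proof produces one diffeomorphism whose invariants are non-zero for both orientations of $W$. It has the following further properties.

\begin{corollary}\label{C:Main}
There is an exotic diffeomorphism $f$ of $W$, equal to the identity on a ball, such that
\begin{enumerate}
\item for any metric $g$ of positive scalar curvature, the metrics $(f^k)^*g$ with $k\in\Z$ lie in distinct components of the space of such metrics;
\item the images of the connected sum 3-sphere under the powers of $f$ are topologically isotopic, but no two are smoothly isotopic;
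\item for every $n\geq 0$, the diffeomorphism $f\#\mathrm{id}$ has infinite order in both $\Tcal(W\# n\CPbar)$ and $\Tcal(W\# n\CP)$.
\end{enumerate}
\end{corollary}

The method of \cite{BK} produces exotic diffeomorphisms of $X$ from a 4-manifold $Z$ such that
\begin{enumerate}
\item[(a)] $Z$ is simply connected,
\item[(b)] $Z$ has an odd Seiberg-Witten invariant,
\item[(c)] $Z\#(S^2\times S^2)$ is diffeomorphic to $X$.
\end{enumerate}
For $X=W$, the first two conditions make $Z$ an exotic $S^2\times S^2$. Baykur has constructed exotic copies of $\#^3(S^2\times S^2)$ \cite{BaySmall}, and an exotic symplectic $S^2\times S^2$ has very recently been announced \cite{Pencils}. An example of the latter which also satisfied (c) would give another route to Theorem \ref{Tintro:Main}. Our proof uses no exotic smooth structure. It is also independent of the exotic diffeomorphisms of $S^4$ announced by Kang-Park-Taniguchi \cite{KPT}, since by Corollary \ref{C:Main}(2) no non-zero power of $f$ is isotopic to a diffeomorphism supported in a ball.

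We drop condition (a) and replace the connected sum in (c) by surgery on a loop which is freely homotopic to its inverse. Qiu found a formula for the families invariant of such a surgery \cite{Qiu2}. After recalling the invariants in Section \ref{S:Invariants}, we prove the version of this formula needed for $b^+=2$ in Section \ref{S:Surgery}. In Section \ref{S:Z} we construct $Z$ and the loop. The manifold $Z$ is a variant of the symplectic cohomology $S^2\times S^2$ of Akhmedov \cite{Akh} and Fintushel-Park-Stern \cite{FPS}, with the framings in the gluing changed. The main step is Section \ref{S:Standard}, where we show that this single surgery turns $Z$ into the standard $W$. The results above are deduced in Section \ref{S:Main}.

\section{Seiberg-Witten invariants of diffeomorphisms}\label{S:Invariants}

\subsection{The zero chamber}

Let $X$ be a closed oriented smooth 4-manifold with $H_1(X;\Z)=0$. We identify $H_2(X;\Z)$ with $H^2(X;\Z)$, and a spin$^c$ structure with its first Chern class $c$. Given a metric $g$ and a self-dual 2-form $\eta$, the Seiberg-Witten equations for a spinor $\Phi$ and a connection $A$ on the determinant line are
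\[
D_A\Phi=0,\qquad F_A^++2\pi i\eta=q(\Phi),
\]
where $q$ is the usual quadratic map. The expected dimension of the moduli space is $d(c)=\frac14(c^2-2\chi(X)-3\sigma(X))$. Reducible solutions exist exactly when the harmonic part of $\eta$ equals the self-dual harmonic part $c^+$ of $c$.

Assume that $c^2>0$, and call $(g,\eta)$ \emph{small} if $\|\eta\|_{L^2}<1$. The small parameters form a contractible space. They admit no reducibles, because $\|c^+\|^2\geq c^2\geq1$. This choice of parameters is the zero chamber of \cite{BT}. When $d(c)=0$, we write $SW(X,c)$ for the count of solutions at a generic small parameter.

\begin{definition}
Suppose $c^2>0$ and $d(c)=-1$. Let $f$ be an orientation preserving diffeomorphism with $f^*c=c$. Choose a generic small parameter $p$ and a generic path of small parameters from $p$ to $f^*p$. The number of solutions over this path is denoted by $SW(f,c)\in\Z_2$.
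\end{definition}

\begin{proposition}[\cite{Rub01,BT}]\label{P:Properties}
Let $X$ be simply connected.
\begin{enumerate}
\item The map $SW(\,\cdot\,,c)$ is a homomorphism on the stabiliser of $c$ in the mapping class group. Counting with signs lifts it to a homomorphism $\Tcal(X)\to\Z$.
\item For $f\in\Tcal(X)$ and any orientation preserving diffeomorphism $k$, we have $SW(k^{-1}fk,k^*c)=\pm SW(f,c)$.
\item For fixed $f\in\Tcal(X)$, only finitely many of the integers $SW(f,c)$ are non-zero.
\item If $g$ and $f^*g$ are joined by a path of positive scalar curvature metrics, then $SW(f,c)=0$. For $f\in\Tcal(X)$ this holds over $\Z$.
\end{enumerate}
\end{proposition}

\begin{remark}\label{R:Large}
Suppose $w\in H^2(X;\R)$ satisfies $w^2=c\cdot w=0$ and $f^*w=\pm w$. Consider triples $(g,\omega,\eta)$ with $(g,\eta)$ small and $\omega$ a closed 2-form whose class lies in $\R w$, and perturb the equations by $\omega^++\eta$. Since $(c-[\omega])^2=c^2$, there are still no reducibles. These triples form a contractible $f$-invariant space containing the small parameters, so they can also be used to calculate $SW(f,c)$.
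\end{remark}

\subsection{Connected sums}

The following is needed only for Corollary \ref{C:Main}. A general chamber for a mapping torus is a homotopy class of nowhere zero sections of the bundle $H^+$ of self-dual harmonic forms. The zero chamber is given by $-c^+$.

Let $X=X_1\#X_2$ be simply connected and let $c=c_1+c_2$, where $c_1^2>0$ and $d(c)=-1$. The section $-c_1^+$ is nowhere zero for every metric on $X$, so it defines a chamber for every $f\in\Tcal(X)$. Denote the resulting isotopy invariant by $SW_{c_1}(f,c)\in\Z$. It vanishes on the identity, and it equals $SW(f,c)$ if $c_2=0$. Tomlin's connected sum formula has the following special case.

\begin{theorem}[\cite{Tomlin}]\label{T:Sum}
Suppose $c_2^2=\sigma(X_2)$ and $f=f_1\#f_2$, where $f_i$ acts trivially on $H_2(X_i;\Z)$ and is the identity on the connected sum ball. Then
\[
SW_{c_1}(f,c)=
\begin{cases}
SW(f_1,c_1)&\text{if } b^+(X_2)=0,\\
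0&\text{if } b^+(X_2)>0.
\end{cases}
\]
\end{theorem}

Indeed, the general formula multiplies the invariant of the first family by the degree of the monopole map of the second. The Dirac index on $X_2$ is zero, so this degree is the Euler class of $H^+(X_2)$, which is a trivial bundle.

\section{Surgery formula}\label{S:Surgery}

Let $Z$ be a closed oriented 4-manifold with $H_1(Z;\Z)=0$, and let $c$ be a characteristic class with $c^2>0$ and $d(c)=0$. For a framed loop $\gamma:S^1\times D^3\to Z$ with exterior $Z_0$, write
\[
Z_\gamma=Z_0\cup(D^2\times S^2),\qquad S=\{0\}\times S^2.
\]
Since $\gamma$ is null-homologous, $S^1\times\{\mathrm{pt}\}$ bounds a surface $\Gamma\subset Z_0$. The closed surface $\hat\Gamma=\Gamma\cup(D^2\times\{\mathrm{pt}\})$ meets $S$ once. Any characteristic class $\hat c$ on $Z_\gamma$ which agrees with $c$ on $Z_0$ satisfies $\hat c\cdot S=0$, $\hat c^2=c^2$ and $d(\hat c)=-1$.

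Fix a reflection $\rho$ of $\R^3$. We say that an orientation preserving diffeomorphism $\iota$ of $Z$ \emph{reverses} $\gamma$ if $\iota\gamma(z,x)=\gamma(\bar z,\rho x)$. In this case $\iota|_{Z_0}$ extends over $D^2\times S^2$ by the same formula, giving a diffeomorphism $h$ of $Z_\gamma$ with $h_*[S]=-[S]$.

We use the standard gluing theory along $Y=S^1\times S^2$, with its product metric and torsion spin$^c$ structure. See \cite[Chapter 4]{Nic}, the proof of \cite[Proposition 2.2]{OS}, and \cite{Qiu2} for families. The solutions on $Y$ form a Morse-Bott circle $\Jcal$ of flat connections. On a manifold $M$ with a cylindrical end modelled on $Y$ and a compactly supported perturbation, finite energy solutions converge exponentially. This defines a limit map $\Mcal(M)\to\Jcal$. Let $M_L$ be obtained by joining $M_1$ and $M_2$ along a neck of length $L$. We need two facts.
\begin{enumerate}
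\item[(G1)] Moduli spaces of bounded energy over a compact family of parameters are compact. As $L\to\infty$, solutions on $M_L$ in a fixed spin$^c$ structure subconverge to points of $\Mcal(M_1)\times_\Jcal\Mcal(M_2)$, with uniform exponential decay of curvature along the neck.
\item[(G2)] Suppose $\Mcal(M_1)$ consists of regular irreducibles, $\Mcal(M_2)$ consists of regular reducibles with invertible Dirac operator, and the limit maps are transverse. Then for large $L$ the moduli space of $M_L$ is regular, and is diffeomorphic to the part of the fibre product which glues to the given spin$^c$ structure. The same holds for parametrised moduli spaces when the perturbation on $M_2$ depends on a real parameter.
\end{enumerate}

The next formula is due to Qiu \cite{Qiu2}. We give a proof because we need it in the zero chamber, with $b^+(Z)=1$.

\begin{theorem}[Surgery Formula]\label{T:Surgery}
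If $\iota$ reverses $\gamma$ and $h^*\hat c=\hat c$, then
\[
SW(h,\hat c)\equiv SW(Z,c)\pmod 2.
\]
\end{theorem}

\begin{proof}
Give $Z_0$ a cylindrical end metric $g_0$ and a generic compactly supported perturbation $\eta_0$ with $\|\eta_0\|<1$. For a finite energy solution, the form $\frac{i}{2\pi}F_A$ has square integrating to $c^2\geq1$. Hence the energy is bounded and there are no reducibles. With a positive scalar curvature metric, the moduli space of $S^1\times D^3$ is a circle of regular reducibles mapping diffeomorphically to $\Jcal$. By (G2), $\Mcal_0=\Mcal(Z_0)$ is a finite set whose cardinality is congruent to $SW(Z,c)$.

Extend $\Gamma$ along the end and set
\[
\tau(A,\Phi)=\frac{i}{2\pi}\int_\Gamma F_A,\qquad n=\langle\hat c,\hat\Gamma\rangle.
\]
The map $\iota$ is an isometry on the end. We can therefore choose a path $(g_s,\eta_s)$, $0\leq s\leq1$, from $(g_0,\eta_0)$ to $\iota^*(g_0,\eta_0)$ which is constant on the end and has $\|\eta_s\|<1$. By (G1) there is a constant $r$ such that $|n-\tau|<r$ for every solution over this path.

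Give $D^2\times S^2$ the product of a rotationally symmetric metric of non-negative curvature, with cylindrical end, and the round metric. Let $\omega$ be the pullback of a compactly supported, rotationally symmetric 2-form of integral one on the first factor. Then $h^*\omega=-\omega$, and $\omega$ is dual to $S$. By spreading $\omega$ over a long piece of the cylinder, we can make $r|\omega|$ as small as we like compared with the scalar curvature.

Perturb the equations on $D^2\times S^2$ by $t\omega^+$, where $|t|\leq r$. The Weitzenb\"ock formula shows that every finite energy solution is reducible. For such a solution, $\frac{i}{2\pi}F_A-t\omega$ is exact, anti-self-dual and exponentially decaying, so it vanishes by Stokes' theorem. There is thus exactly one solution $A_t$ for each $t$, and its Dirac operator is invertible by the Weitzenb\"ock formula. The rest of the linearisation is independent of $t$, so $A_t$ is regular, as it is for $t=0$ \cite{OS}. The limit of $A_t$ has holonomy $e^{\pm2\pi it}$. Consequently the parametrised moduli space $[-r,r]$ maps to $\Jcal$ by a local diffeomorphism.

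A pair $(x,A_t)$ lies in the fibre product and glues to the spin$^c$ structure $\hat c$ exactly when
\begin{equation}\label{E:Match}
\tau(x)+t=n.
\end{equation}
Join the two pieces along a long neck and consider the concatenation of the paths
\[
(g_0,t\omega,\eta_0),\quad -r\leq t\leq r,\qquad\text{and}\qquad (g_s,r\omega,\eta_s),\quad 0\leq s\leq1.
\]
Its final point is the pullback of its initial point by $h$, so it calculates $SW(h,\hat c)$ by Remark \ref{R:Large}. On the second path \eqref{E:Match} is never satisfied, and (G1) shows that there are no solutions. On the first path, each $x\in\Mcal_0$ satisfies \eqref{E:Match} for exactly one $t\in(-r,r)$. By (G2) the solutions over this path are regular and in bijection with $\Mcal_0$.
\end{proof}

\section{A symplectic homology $S^2\times S^2$}\label{S:Z}

\subsection{Blocks}

Let $\Delta\subset T^2=S^1\times S^1$ be a small disc centred at $(1,1)$, and let $T_0$ be the closure of its complement. Identify $\partial T_0$ with $S^1$. We use the curves
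\[
a=S^1\times\{-1\},\qquad b=\{-1\}\times S^1,
\]
and a simple closed curve $\kappa\subset T_0$ in the class $[a]-[b]$ which meets each of them once.

\begin{definition}
A \emph{block} is a compact oriented 4-manifold with corners, together with an identification of its boundary with $\partial(T_0\times T_0)$. We call $S^1\times T_0$ its \emph{incoming face} and $T_0\times S^1$ its \emph{outgoing face}.
\end{definition}

Take copies $T_1,\dots,T_4$ of $T_0$ and form the genus two surfaces $\Sigma=T_1\cup T_3$ and $\Sigma'=T_2\cup T_4$, gluing boundaries by $z\mapsto\bar z$. Up to the order of the factors, $\Sigma\times\Sigma'$ is the union of the four blocks $T_i\times T_{i-1}$, with indices modulo 4. The outgoing face of each is glued to the incoming face of the next by
\begin{equation}\label{E:Glue}
(x,z)\longmapsto(\bar z,x).
\end{equation}
Write $[B_1,B_2,B_3,B_4]$ for the closed manifold obtained by replacing $T_i\times T_{i-1}$ with a block $B_i$.

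Our blocks come from Seifert surfaces. Let $F$ be $T_0$ or $D^2$, and let $j:F\to S^3$ be an embedding with boundary knot $K$. We regard $F$ as properly embedded in the exterior $E$ of $K$. Write $\partial E=K\times S^1$, where the second factor is the meridian and $\partial F=K\times\{1\}$. Then $\partial(E\times S^1)=K\times T^2$. A bicollar of $F$ and the $S^1$ direction determine a neighbourhood $F\times\Delta$ of $F\times\{1\}$. Set
\[
B(j)=\overline{(E\times S^1)-(F\times\Delta)}.
\]
Its boundary is identified with $\partial(F\times T_0)$. If $F$ is a disc, then $B(j)=D^2\times T_0$.

Let $j_0:T_0\to S^3$ be obtained from a disc by adding a small unknotted tube, so that $a$ and $b$ bound compressing discs on opposite sides. Define $B_0=B(j_0)$.

Let $j_1:T_0\to S^3$ be a page of the open book with monodromy $\psi=t_at_b$, the product of the Dehn twists about $a$ and $b$. The binding is a trefoil, and the page is a plumbing of two Hopf bands with cores $a$ and $b$. We take $\psi$ to preserve area and to be the identity near $\partial T_0$. The block $B(j_1)$ is a $T_0$-bundle over $T_0$. If $P$ is the pair of pants obtained by cutting the base along $b$, then $B(j_1)$ is obtained from $T_0\times P$ by gluing the fibres over the two copies of $b$ using $\psi$. On $H_1(T_0;\Z)$ we have
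\begin{equation}\label{E:Psi}
\det(\psi_*-1)=1,\qquad \psi_*^3=-1.
\end{equation}

Choose a map $u:T_0\to S^1$ which has degree one on $a$ and on $b$, and equals $1$ near $\kappa\cup\partial T_0$. For example, $u$ can be supported near a parallel copy of $\kappa$. Define $B$ to be $B(j_1)$ with its outgoing face reparametrised by $(x,z)\mapsto(x,u(x)z)$, and set
\[
Z=[B,B,B,B].
\]

\subsection{The invariants of $Z$}

Choose points on the circles $\partial T_2\subset\Sigma'$ and $\partial T_1\subset\Sigma$. The corresponding surfaces $F_1=\Sigma\times\{\mathrm{pt}\}$ and $F_2=\{\mathrm{pt}\}\times\Sigma'$ lie in the union of the faces, and hence in $Z$. They have square zero and meet once.

\begin{proposition}\label{P:Z}
We have $H_1(Z;\Z)=0$, and $F_1,F_2$ form a basis of $H_2(Z;\Z)$. In particular $Z$ is spin. Writing $\overline Z$ for $Z$ with the opposite orientation,
\[
SW(Z,2F_1+2F_2)=\pm1,\qquad SW(\overline Z,2F_1-2F_2)=\pm1.
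\]
\end{proposition}

\begin{proof}
By \eqref{E:Psi}, the bundle projection gives an isomorphism $H_1(B)\to H_1(T_0)$. Thus the incoming face generates $H_1(B)$, while the outgoing face, which lies over $\partial T_0$, maps to zero. All the blocks share the corner torus, so their first homology groups generate $H_1(Z)$. Every incoming face is also an outgoing face, hence $H_1(Z)=0$. Since $\chi(Z)=4$, the hyperbolic pair $F_1,F_2$ is a basis of $H_2(Z)$.

The area form of the fibre extends to a closed 2-form $\alpha$ on $B(j_1)$, by pulling it back to $T_0\times P$. Let $\beta$ be the pullback of the area form of the base. Then $\alpha^2=\beta^2=0$ and $\alpha\wedge\beta>0$. On a collar of the outgoing face of $B$, with normal coordinate $r$ and angle $\theta$, we can write $\beta=dr\wedge(d\theta+\nu)$ with $\nu=d\arg u$. Replace this by
\[
dr\wedge(d\theta+\varphi(r)\nu),
\]
where $\varphi$ is $0$ near the face and $1$ near the other end of the collar. The new form is closed and has square zero, and its product with $\alpha$ is unchanged. Now $\alpha$ and $\beta$ agree near $\partial B$ with the two area forms of $T_0\times T_0$.

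Let $\omega_1$ equal $\alpha$ on the first and third blocks and $\beta$ on the other two. Define $\omega_2$ in the opposite way. Near the faces these are the area forms of $\Sigma$ and $\Sigma'$, so they are smooth. The forms $\omega_1+\omega_2$ and $\omega_1-\omega_2$ are symplectic on $Z$ and $\overline Z$ respectively.

For the first form, $F_1$ and $F_2$ are symplectic surfaces of genus two. By the adjunction formula the canonical class is $2F_1+2F_2$, which pairs positively with the symplectic form. Taubes' chamber is therefore the zero chamber, and the invariant is $\pm1$ by \cite{Taubes}. For the second form, apply the same argument to $F_1$ and $-F_2$.
\end{proof}

\subsection{A reversible loop}

Fix an interior point $p$ of the fibre $T_0$, in the collar where $\psi$ is the identity. Let $\gamma$ be the loop $\{p\}\times\kappa$ in the first block of $Z$, lying over the curve $\kappa$ of the base. Of its two framings, choose the one for which $Z_\gamma$ is spin.

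\begin{lemma}\label{L:Reverse}
There is a diffeomorphism of $Z$ which reverses $\gamma$ and is the identity near $F_1\cup F_2$.
\end{lemma}

\begin{proof}
Move $\gamma$ to a curve $\{z\}\times\kappa$ in the incoming face, with $z$ chosen so that this curve misses $F_1\cup F_2$. In the fourth block it is the curve $\kappa\times\{\bar z\}$ of the outgoing face. Since $u=1$ on $\kappa$, it is a copy of $\kappa$ in a single fibre. Push it into the interior and transport it three times around the curve $a$ of the base. The result is $\psi^{\pm3}(\kappa)$. Oriented non-separating simple closed curves in $T_0$ are determined up to isotopy by their homology classes, so by \eqref{E:Psi} this is $\kappa$ with the opposite orientation.

Returning to the first block, we obtain a homotopy from $\gamma$ to its reverse in $Z-(F_1\cup F_2)$. By general position it can be taken to be an isotopy, and we extend it to an ambient isotopy. The time one map preserves the spin structure, hence also the chosen class of framings. After a further isotopy near $\gamma$, it reverses $\gamma$.
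\end{proof}

\section{Identifying the surgered manifold}\label{S:Standard}

In this section we show that $Z_\gamma$ is diffeomorphic to $W$, by replacing the copies of $B$ with $B_0$ one at a time.

A curve $\{z\}\times a$ or $a\times\{z\}$ in a face has a \emph{product framing}, given by the direction of the circle factor. Up to isotopy the framed curve does not depend on $z$, and \eqref{E:Glue} preserves product framings. For a block $C$, let $C^+$ be the result of attaching a 2-handle along $\{z\}\times a$ in the incoming face, with the product framing. The boundary of $C^+$ does not depend on $C$.

Our first lemma is a form of the fact that knot surgery is undone by one stabilisation \cite{Akb,Auckly}, in which we also keep track of the Seifert surface.

\begin{lemma}\label{L:Handle}
There is a diffeomorphism $B^+\to B_0^+$ which is the identity on the boundary.
\end{lemma}

\begin{proof}
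Consider any embedding $j:T_0\to S^3$. The complement of $E\times S^1$ in $S^3\times S^1$ is a neighbourhood $(K\times S^1)\times D^2$ of the torus $K\times S^1$, and $\{z\}\times a$ is a meridian of this torus. The 2-handle can therefore be realised as $\delta\times D^2$, where $\delta\subset K\times S^1$ is a small disc about $(z,-1)$. It follows that $B(j)^+$ is the exterior of an embedding $e_j:N\to S^3\times S^1$, where
\[
N=\big(\overline{(K\times S^1)-\delta}\times D^2\big)\cup(T_0\times\Delta).
\]
As an abstract oriented manifold, $N$ is independent of $j$. The punctured torus is an annulus around $K\times\{1\}$ together with a band. The part of $N$ over the annulus only adds a collar to $T_0\times\Delta$, and the part over the band is a 1-handle. Thus $N$ is a 1-handlebody whose three cores are $a$, $b$ and a circle $\{z'\}\times S^1$.

The reparametrisation by $u$ extends to a diffeomorphism $\hat u$ of $N$, which rotates the discs of $T_0\times\Delta$ and is the identity elsewhere. With their given boundary identifications, $B^+$ and $B_0^+$ are the exteriors of $e_{j_1}\hat u$ and $e_{j_0}$. It suffices to show that these two embeddings are isotopic.

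They induce the same map to $\pi_1(S^3\times S^1)=\Z$. By general position we can isotope them to agree on the 0-handle and on the cores of the 1-handles. What remains is a difference of framings in $\pi_1(SO(3))=\Z_2$ on each 1-handle. This is the difference between the two pullbacks of a spin structure on $S^3\times S^1$. On the third core both framings are invariant under rotation of $S^1$, so the difference is zero. The Seifert framings of $a$ and $b$ are $0$ for $j_0$ and $\pm1$ for $j_1$, so $e_{j_0}$ and $e_{j_1}$ differ on both of these cores. Since $u$ has odd degree on $a$ and $b$, composing with $\hat u$ removes both differences.
\end{proof}

Let $C$ be a block. An \emph{outgoing disc} in $C$ is a properly embedded disc whose boundary is a curve $a\times\{z\}$ in the outgoing face, and over which the product framing extends. A neighbourhood of such a disc is a 2-handle attached to the next block in the manner of Lemma \ref{L:Handle}. This gives the following.

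\begin{corollary}\label{C:Replace}
If $B_i$ has an outgoing disc and $B_{i+1}=B$, then replacing $B_{i+1}$ by $B_0$ does not change the diffeomorphism type of $[B_1,B_2,B_3,B_4]$.
\end{corollary}

The block $B_0$ has an outgoing disc, namely the compressing disc for $a$ in $S^3\times\{1\}$. The product framing extends over it as the $S^1$ direction of $S^3\times S^1$. To begin the process we need an outgoing disc in $B_\gamma$, the result of surgery on $\gamma\subset B$.

\begin{lemma}\label{L:Disc}
The block $B_\gamma$ has an outgoing disc.
\end{lemma}

\begin{proof}
We first construct a section $R$ of the bundle $B\to T_0$ which contains $\gamma$ and has boundary $a\times\{z\}$. Let $b_0,b_1\subset\partial P$ be the two copies of $b$. A section is a map $s$ from $P$ to the interior of the fibre with $s|_{b_1}=\psi\circ s|_{b_0}$.

Let $y$ be a loop in the fibre based at $p$, which is parallel to $b$ and crosses $a$ once. Then $\psi(y)=t_a(y)$, so $\psi(y)y^{-1}$ is freely homotopic to $a^{\pm1}$. Replacing $y$ by $y^{-1}$ changes the sign. Define $s$ to be $y$ on $b_0$, to be $\psi(y)$ on $b_1$, and to be the constant $p$ on the arc $\kappa\cap P$. Cutting $P$ along this arc leaves an annulus, over which we extend $s$ by a free homotopy. In this way we can make $s|_{\partial T_0}$ a diffeomorphism onto $a$, of whichever orientation we choose.

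In the coordinates of $B(j_1)$, the curve $a\times\{z\}$ of $B$ is $\{(x,u(x)z):x\in a\}$. Since $u$ has degree one on $a$, this curve is isotopic in the torus $a\times S^1$ to the graph of a diffeomorphism $S^1\to a$. Choosing the orientation accordingly, we obtain an embedded punctured torus $R$ with the required boundary. It contains $\gamma$ as a non-separating curve.

The normal bundle of $R$ is the vertical tangent bundle. The product framing of $\partial R$ is tangent to the torus $a\times S^1$, so it is given by the tangent direction of $a$. Let $\xi$ be the constant vector field on $T_0\subset T^2$ parallel to $a$. Then $s^*\xi$ extends the product framing over $P$. The extension of $\psi$ to $T^2$ is isotopic to a linear map, so $d\psi(\xi)$ has winding number zero relative to $\xi$ along every loop. Hence $s^*\xi$ can be deformed near $b_1$ to respect the gluing. We conclude that the product framing extends to a nowhere zero normal field on $R$.

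The map $\pi_1(SO(2))\to\pi_1(SO(3))$ is onto. We can therefore represent the chosen framing of $\gamma$ by a tube $S^1\times D^3$ which meets $R$ in $S^1\times[-v,v]$, for a unit vector $v$. Remove this annulus from $R$ and add the discs $D^2\times\{\pm v\}\subset D^2\times S^2$. The result is an embedded disc in $B_\gamma$ with the same boundary as $R$. The normal field has the same winding number in the plane $v^\perp$ along the two ends of the annulus. The normal planes $T_vS^2$ and $T_{-v}S^2$ of the added discs are copies of $v^\perp$ with opposite orientations. The two discs thus make opposite contributions to the relative Euler number, and the product framing extends over the whole disc.
\end{proof}

The last ingredient is an instance of the handle trading of Fintushel-Stern \cite{FS}.

\begin{lemma}\label{L:Trade}
The manifold $[B_0,B_0,B_0,B_0]$ is diffeomorphic to $S^2\times S^2$.
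\end{lemma}

\begin{proof}
Let $D$ be the disc from which $j_0(T_0)$ was obtained. Choose the neighbourhood $T_0\times\Delta$ of $j_0(T_0)$ inside the neighbourhood $D\times\Delta$ of $D$, so that they agree near $\partial D\times\Delta$. Let $C$ be the closure of their difference. Then $B_0=(D^2\times T_0)\cup C$.

Regroup the pieces by attaching the copy of $C$ in each block to the copy of $D^2\times T_0$ in the next block. The gluing map \eqref{E:Glue} extends to a diffeomorphism $T_0\times\Delta\to D^2\times T_0$. This copy of $D^2\times T_0$ therefore refills the neighbourhood of $j_0(T_0)$, and its union with $C$ is $D\times\Delta$. We obtain four copies of $D^2\times D^2$, glued cyclically along their faces by \eqref{E:Glue}. This is the decomposition of $S^2\times S^2$ into products of hemispheres.
\end{proof}

\begin{theorem}\label{T:Standard}
The manifold $Z_\gamma$ is diffeomorphic to $W$.
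\end{theorem}

\begin{proof}
Apply Corollary \ref{C:Replace} three times, first with the disc of Lemma \ref{L:Disc} and then with the outgoing disc of $B_0$. This gives
\[
Z_\gamma=[B_\gamma,B,B,B]\cong[B_\gamma,B_0,B,B]\cong[B_\gamma,B_0,B_0,B]\cong[B_\gamma,B_0,B_0,B_0].
\]
Thus $Z_\gamma$ is obtained by surgery on a loop in $[B,B_0,B_0,B_0]$. The fourth block of this manifold has an outgoing disc, so Corollary \ref{C:Replace} and Lemma \ref{L:Trade} give
\[
[B,B_0,B_0,B_0]\cong[B_0,B_0,B_0,B_0]\cong S^2\times S^2.
\]
Surgery on a loop in a simply connected 4-manifold is connected sum with an $S^2$-bundle over $S^2$. Since $Z_\gamma$ is spin, the bundle is trivial.
\end{proof}

\section{Exotic diffeomorphisms of $\#^2(S^2\times S^2)$}\label{S:Main}

Let $x_i,y_i\in H_2(W;\Z)$ be the classes of the two factors in the $i$th summand. Set
\[
c=2x_1+2y_1,\qquad \bar c=2x_1-2y_1.
\]
These are characteristic classes of square $8$ on $W$ and $\overline W$ respectively, and both have expected dimension $-1$.

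\begin{proposition}\label{P:Odd}
There is an $f\in\Tcal(W)$ such that $SW(f,c)$, calculated on $W$, and $SW(f,\bar c)$, calculated on $\overline W$, are both odd.
\end{proposition}

\begin{proof}
Let $h$ be the diffeomorphism of $Z_\gamma$ determined by Lemma \ref{L:Reverse}. It fixes $F_1$ and $F_2$. Their orthogonal complement in $H_2(Z_\gamma;\Z)$ is a hyperbolic plane containing the non-zero isotropic class $[S]$. Since $h_*[S]=-[S]$, the map $h_*$ is $-1$ on this plane.

By Wall's theorem \cite{Wall}, every isometry of $H_2(W;\Z)$ is induced by a diffeomorphism. We can therefore choose the identification in Theorem \ref{T:Standard} so that $F_1=x_1$ and $F_2=y_1$. Theorem \ref{T:Surgery} and Proposition \ref{P:Z} then give
\[
SW(h,c)=SW(h,\bar c)=1\in\Z_2.
\]

Consider the involution of the first $S^2\times S^2$ given by a half turn of one factor, and the involution of the second given by a reflection in each factor. Both have two-dimensional fixed sets. Their equivariant connected sum $h_0$ acts on $H_2(W;\Z)$ in the same way as $h$. The Gromov-Lawson connected sum construction \cite{GL} can be performed equivariantly at fixed points, so $h_0$ preserves a metric of positive scalar curvature. By Proposition \ref{P:Properties}(4), both invariants of $h_0$ vanish. Take $f=h\circ h_0$.
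\end{proof}

\begin{theorem}\label{T:Main}
The group $\Tcal(W)$ surjects onto $\Z^\infty$.
\end{theorem}

\begin{proof}
Let $\mathcal C$ be the set of characteristic classes of square $8$. By Proposition \ref{P:Properties}(1) and (3), the invariants define a homomorphism
\[
\Tcal(W)\longrightarrow\bigoplus_{\mathcal C}\Z.
\]
For each integer $n$, Wall's theorem provides a diffeomorphism $k_n$ such that $k_n^*$ fixes $y_1$ and $x_2$, and
\[
k_n^*x_1=x_1+nx_2,\qquad k_n^*y_2=y_2-ny_1.
\]
By Propositions \ref{P:Properties}(2) and \ref{P:Odd}, the integer $SW(k_n^{-1}fk_n,c+2nx_2)$ is odd. The image of the homomorphism is therefore not supported on any finite subset of $\mathcal C$, so it is not finitely generated. As a subgroup of a countable free abelian group, it is isomorphic to $\Z^\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Main}]
Isotope the diffeomorphism $f$ of Proposition \ref{P:Odd} so that it is the identity on a ball. For $k\neq0$, the integers $SW(f^k,c)$ and $SW(f^k,\bar c)$ are non-zero. Statement (1) follows from Proposition \ref{P:Properties}(4).

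The spheres in (2) are topologically isotopic because $f$ is topologically isotopic to the identity. If two of them were smoothly isotopic, then some $f^k$ with $k\neq0$ would be isotopic to a diffeomorphism preserving the connected sum sphere. This diffeomorphism preserves each side, since it acts trivially on homology. By Cerf's theorem \cite{Cerf} we may assume that it is the identity near the sphere, so that it has the form $f_1\#f_2$. Theorem \ref{T:Sum} with $c_2=0$ gives $SW(f^k,c)=0$, a contradiction.

For (3), apply Theorem \ref{T:Sum} with $X_1=W$, $X_2=n\CPbar$ and $c_2$ the sum of the exceptional classes. We obtain
\[
SW_c(f^k\#\mathrm{id},c+c_2)=SW(f^k,c)\neq0.
\]
The statement for $W\#n\CP$ follows in the same way from $\overline W$ and $\bar c$.
\end{proof}

Two neighbouring cases are not covered by these arguments. The first is $2\CP\#2\CPbar$. Surgery on $\gamma$ with the other framing gives this manifold, but the resulting diffeomorphism $h$ preserves no characteristic extension of $2F_1+2F_2$, so Theorem \ref{T:Surgery} does not apply.

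The second is the rational surface $\CP\#2\CPbar$, whose reverse has $b^+=2$. There the method would need a homology $\CP$ with an odd Seiberg-Witten invariant, and a reversible loop on which surgery gives a standard manifold. We do not know whether such a pair exists.

\end{document}
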